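\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hs}{\mathfrak h}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}

\title[Uniform exponential growth for coarse median actions]{Uniform exponential growth for groups with uniformly proper actions on coarse median spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Uniform exponential growth, coarse median spaces, product actions, hierarchically hyperbolic groups, CAT(0) cube complexes}

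\begin{document}

\begin{abstract}
Let $G$ act uniformly properly on a geodesic coarse median space of finite rank, coarsely preserving the median. We prove that every finite symmetric subset of $G$ either generates a virtually abelian group, or has two words of uniformly bounded length that freely generate a free semigroup. This extends a theorem of Wan and Yang on proper product actions on hyperbolic spaces.

As corollaries, locally uniform exponential growth holds for all hierarchically hyperbolic groups, and for all groups acting with uniformly bounded stabilizers on CAT(0) cube complexes of any finite dimension.
\end{abstract}
\maketitle

\section{Introduction}

Consider a group $H$ with a finite generating set $S$. In this paper \emph{symmetric} means that $S=S^{-1}$ and $1\in S$, so that $S^n$ is a ball in the word metric. Put
\[
\omega(H,S)=\lim_{n\to\infty}|S^n|^{1/n},\qquad \omega(H)=\inf_S\omega(H,S),
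\]
where the infimum runs over finite symmetric generating sets. The group $H$ has \emph{uniform exponential growth} when $\omega(H)>1$. A group $G$ has \emph{locally uniform exponential growth} when a single $\omega_0>1$ bounds $\omega(H)$ from below for all finitely generated $H\le G$ that are not virtually abelian. Two elements form a \emph{free pair} if they freely generate a free semigroup. A free pair in $S^N$ gives $\omega(H,S)\ge 2^{1/N}$.

Exponential growth is uniform for hyperbolic groups \cite{Kou}, relatively hyperbolic groups \cite{Xie}, linear groups in characteristic zero \cite{EMO} and subgroups of mapping class groups \cite{Man}. It is not uniform in general \cite{Wil}. Sauer and Schesler \cite{SS} recently showed that it fails to be uniform for Thompson's group $V$ and for some acylindrically hyperbolic group.

For nonpositively curved groups of higher rank, the known results need extra hypotheses. Kar and Sageev \cite{KS} treated free actions on CAT(0) square complexes. Gupta, Jankiewicz and Ng \cite{GJN} removed freeness in dimension two, and in higher dimensions treated complexes with isolated flats. Abbott, Ng and Spriano \cite{ANS} treated virtually torsion-free hierarchically hyperbolic groups that are not quasi-isometric to a product with $\Z$. Together with the appendix by Gupta and Petyt, their paper also covers virtually torsion-free groups acting geometrically on a cube complex with a factor system. Finally, Wan and Yang \cite[Theorem 1.1]{WY} obtained locally uniform exponential growth for proper actions on finite products of hyperbolic spaces, assuming coarsely dense orbits or a shadowing property on the factors.

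All of these spaces are coarse median spaces of finite rank in the sense of Bowditch \cite{Bow13}. The aim of this paper is to show that this structure is enough.

\subsection{Uniform exponential growth}
By a \emph{coarse median action} we mean an isometric action on a geodesic coarse median space of finite rank that preserves the median up to a bounded error. Its \emph{type} records the rank and the coarse median constants (Definition \ref{CMDef}). The main result is the following.

\begin{theorem}\label{Main}
For every type there is $R>0$, and for every type and integer $B\ge1$ there is $N$, with the following property. Let $G\curvearrowright X$ be a coarse median action of that type such that
\begin{equation}\label{UP}
|\{\gamma\in G: d(x,\gamma x)\le R\}|\le B\quad\text{for all }x\in X.
\end{equation}
Then for every finite symmetric $S\subset G$, one of the following holds:
\begin{enumerate}
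\item $\langle S\rangle$ is virtually abelian.
\item $S^N$ contains a free pair.
\end{enumerate}
In particular, $G$ has locally uniform exponential growth with $\omega_0=2^{1/N}$.
\end{theorem}

An action is \emph{uniformly proper} if for every $R$ there is a $B$ satisfying \eqref{UP}. Proper cobounded actions are uniformly proper. Properness alone cannot suffice in Theorem \ref{Main}, because every finitely generated group acts properly on a combinatorial horoball, which is hyperbolic.

\subsection{Applications}
The hypotheses of Wan and Yang imply uniform properness \cite[Lemma 3.5]{WY}, so the first corollary contains their theorem.

\begin{corollary}\label{ProdCor}
A group with a uniformly proper, factor-preserving action on a finite product of geodesic hyperbolic spaces has locally uniform exponential growth.
\end{corollary}

For hierarchically hyperbolic groups, the theorem of Wan and Yang applies when there is a BBF-coloring, and such a coloring need not exist even virtually \cite{Hag}. They asked whether the conclusion can fail without one \cite[Question 1.3]{WY}. Earlier, Abbott, Ng and Spriano \cite{ANS} had asked whether a hierarchically hyperbolic group can be neither virtually abelian nor of uniform exponential growth. Both questions have a negative answer.

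\begin{corollary}\label{HHGCor}
Every hierarchically hyperbolic group has locally uniform exponential growth.
\end{corollary}

The last application extends the growth theorem of Kar and Sageev from dimension two to all dimensions. It needs no cocompactness, local finiteness or factor system.

\begin{corollary}\label{CubeCor}
For all $D,B\ge1$ there is $N=N(D,B)$ with the following property. Let $G$ act on a CAT(0) cube complex of dimension at most $D$, with vertex stabilizers of order at most $B$. Then every finite symmetric $S\subset G$ either generates a virtually abelian group or has a free pair in $S^N$. In particular, every cocompactly cubulated group has locally uniform exponential growth.
\end{corollary}

To our knowledge, uniform exponential growth of cocompactly cubulated groups was open in every dimension greater than two. Our constants come from an ultralimit argument and are not effective. We do not recover the results of \cite{GJN} on square complexes with unbounded stabilizers, and we do not address the product set growth studied in \cite{WY}.

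\subsubsection*{\textbf{Structure of the paper.}}
Section \ref{Pre} collects background and introduces \emph{rulers}. These are real functions translated by a group element, and they replace the axes of loxodromic elements. Section \ref{Short} produces a ruler from any set of large displacement. It combines an argument of Sageev \cite{Sag}, adapted to median spaces by Fioravanti \cite{Fio18}, with median maps to $\R$ like those of \cite{Bow20,HHP}. Section \ref{Rigid} is the core of the paper: in the absence of short free pairs, a subgroup of bounded index preserves the ruler up to translation and bounded error. Ping-pong on halfspaces under a dimension bound goes back to \cite{KS,Jan,GJN}; the main new step is the local-to-global Lemma \ref{Global}. Section \ref{Comm} shows that a bounded product of commutators in that subgroup cannot translate the ruler. It uses a version of the transfer character from Caprace's appendix to \cite{CFI}; compare \cite[Theorem F]{Fio18}. Section \ref{UEG} proves Theorem \ref{Main} and its corollaries. The idea used there, of forcing large displacement by exhibiting many commutators, is due to Wan and Yang \cite{WY}.

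\section{Preliminary}\label{Pre}

\subsection{Displacement and free pairs}
For an isometric action on $X$, we write $\tau(g)=\lim_k d(x,g^kx)/k$ for the stable translation length. The \emph{displacement} of a finite set $T$, studied in \cite{BF}, is
\[
\lambda(T,X)=\inf_{x\in X}\max_{t\in T}d(x,tx).
\]
Our commutator convention is $[a,b]=aba^{-1}b^{-1}$. Two elementary facts are used repeatedly.

\begin{lemma}\label{Elem}
Let a group act on a set.
\begin{enumerate}
\item If $P$ is a nonempty subset and $aP,bP$ are disjoint subsets of $P$, then $a,b$ form a free pair.
\item If $S$ is symmetric and $S^kz\ne\langle S\rangle z$, then $|S^kz|\ge k+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is the ping-pong lemma for semigroups. For (2), if $S^jz=S^{j+1}z$, then $S^jz$ is the whole orbit.
\end{proof}

\subsection{Median spaces}
We refer to \cite{Bow13,Fio20} for median algebras. The median is denoted by $\mu$, and by $\med$ in the case of $\R$. The interval $I(a,b)$ is the image of the median morphism $x\mapsto\mu(a,b,x)$. A \emph{halfspace} is a nonempty convex set $\hs$ whose complement $\hs^*$ is nonempty and convex. Two halfspaces are \emph{transverse} if all four intersections of their sides are nonempty. The rank is the maximal number of pairwise transverse halfspaces \cite[Proposition 6.2]{Bow13}.

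A complete connected median metric space $(M,\rho)$ of rank at most $\nu$ has the following properties.
\begin{enumerate}
\item[(M1)] A group of isometries with bounded orbits has a fixed point. Indeed, $M$ has a canonical bi-Lipschitz equivalent CAT(0) metric \cite{Bow16}.
\item[(M2)] Every interval embeds isometrically in $(\R^\nu,\ell_1)$ \cite[Proposition 2.19]{Fio20}. So intervals are separable. Composing $\mu(a,b,\cdot)$ with a coordinate gives a $1$-Lipschitz median morphism $\varphi:M\to\R$ with $\varphi(b)-\varphi(a)\ge\rho(a,b)/\nu$.
\item[(M3)] If $\hs_0\supsetneq\dots\supsetneq\hs_{2\nu}$ are halfspaces, then $\hs_0^*$ and $\hs_{2\nu}$ have disjoint closures \cite[Proposition B]{Fio20}.
\item[(M4)] Nonempty closed convex sets $C,C'$ have a pair of gates: there are $a\in C$ and $b\in C'$ such that $\mu(a,b,\cdot)$ equals $a$ on $C$ and $b$ on $C'$ \cite[Section 2.1]{Fio20}. Closures of convex sets are convex.
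\end{enumerate}

\subsection{Coarse median actions}

\begin{defn}\label{CMDef}
Let $\nu\ge1$ be an integer, $\kappa\ge1$, and $h:\mathbb N\to[0,\infty)$. An isometric action of $G$ on a geodesic space $X$ is a \emph{coarse median action of type $(\nu,\kappa,h)$} if $X$ carries a map $\mu:X^3\to X$ such that:
\begin{enumerate}
\item[(C1)] $d(\mu(x,y,z),\mu(x',y',z'))\le\kappa\,(d(x,x')+d(y,y')+d(z,z')+1)$.
\item[(C2)] For every nonempty $E\subset X$ with $|E|\le p$, there are a finite median algebra $\Pi$ of rank at most $\nu$ and maps $\pi:E\to\Pi$, $\iota:\Pi\to X$ with
\[
d(e,\iota\pi e)\le h(p),\qquad d(\iota\mu(x,y,z),\mu(\iota x,\iota y,\iota z))\le h(p)
\]
for all $e\in E$ and $x,y,z\in\Pi$.
\item[(C3)] $d(\gamma\mu(x,y,z),\mu(\gamma x,\gamma y,\gamma z))\le\kappa$ for all $\gamma\in G$.
\end{enumerate}
\end{defn}

By (C1) and (C2), an identity valid in all median algebras holds in $X$ up to an error depending only on the identity and the type. Bowditch's rank theorem says that $\R^{\nu+1}$ does not quasi-isometrically embed in $X$ \cite[Section 2]{Bow13}.

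Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $n$, and the words ``almost every $n$'', refer to it. Let $(X_n,o_n)$ be pointed spaces of a common type, with metrics rescaled by factors tending to $0$. Their ultralimit $(M,d_\infty)$ is complete and geodesic, and it inherits a Lipschitz median of rank at most $\nu$ \cite[Section 9]{Bow13}. By Zeidler \cite[Section 3.1]{Zei}, this median comes from a median metric $\rho$ that is bi-Lipschitz equivalent to $d_\infty$ and invariant under all median-preserving isometries of $d_\infty$.

We shall also use the following consequence of (C1) and the identities $\mu(x,x,z)=x$ and $\mu(x,y,\mu(x,y,z))=\mu(x,y,z)$.
\begin{enumerate}
\item[(U)] If $(x_n),(y_n)$ represent $x,y\in M$ and $(z_n)$ is an arbitrary sequence, then $(\mu(x_n,y_n,z_n))$ represents a point of $I(x,y)$.
\end{enumerate}

\subsection{Rulers}
For a real function $f$, put $\osc f=\sup f-\inf f$. If its domain carries a ternary operation $\mu$, put
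\[
\dft f=\sup_{x,y,z}|f(\mu(x,y,z))-\med(f(x),f(y),f(z))|.
\]
Two functions $f_1,f_2:X\to\R$ \emph{cross} if the four sets $\{\pm f_1>1\}\cap\{\pm f_2>1\}$ are nonempty. With $U_i=\{f_i>1\}$ and $V_i=\{f_i\ge-1\}$, they fail to cross exactly when
\begin{equation}\label{NoCross}
U_1\cap U_2=\emptyset,\quad\text{or}\quad V_1\cup V_2=X,\quad\text{or}\quad U_1\subset V_2,\quad\text{or}\quad U_2\subset V_1 .
\end{equation}

\begin{defn}
Let $G$ act isometrically on a geodesic space $X$. A \emph{$(\nu,K)$-ruler} is a pair $(f,g)$, where $f:X\to\R$ is $1$-Lipschitz and $g\in G$, such that:
\begin{enumerate}
\item[(R1)] $f\circ g=f+1$ and $\tau(g)\le K$.
\item[(R2)] No $\nu+1$ functions of the form $f\circ\gamma+c$, with $\gamma\in G$ and $c\in\R$, pairwise cross.
\end{enumerate}
\end{defn}

Note that $f$ is onto and $\tau(g)\ge1$.

\section{Short rulers from large displacement}\label{Short}

This section proves the following result. It puts no bound on the cardinality of $T_n$.

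\begin{theorem}\label{RulerThm}
Let $G_n\curvearrowright X_n$ be coarse median actions of type $(\nu,\kappa,h)$. Let $T_n\subset G_n$ be finite symmetric sets with $\lambda_n:=\lambda(T_n,X_n)\to\infty$. Then there are constants $c,K,m$ and, for almost every $n$, a point $o_n\in X_n$, an element $g_n\in T_n^m$ and a function $f_n:X_n\to\R$ with the following properties, where $d_n=cd/\lambda_n$:
\begin{enumerate}
\item $(f_n,g_n)$ is a $(\nu,K)$-ruler on $(X_n,d_n)$, with $f_n(o_n)=0$ and $d_n(o_n,g_no_n)\le K$.
\item $\lim\dft f_n=0$.
\end{enumerate}
\end{theorem}

We begin with the corresponding statement in the limit.

\begin{lemma}\label{Skewer}
Let $(M,\rho)$ be a complete connected median space of rank at most $\nu$. Let $T$ be a symmetric set of isometries with no common fixed point, such that $r:=\sup_{t\in T}\rho(o,to)<\infty$ for some $o\in M$. Then there are $g\in\langle T\rangle$, points $a,b\in M$ and a Lipschitz median morphism $\theta:M\to[0,1]$ such that
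\[
\theta(a)=0,\qquad\theta(b)=1,\qquad\theta=\theta\circ\mu(a,b,\cdot),\qquad \theta(x)>0\Rightarrow\theta(gx)=1 .
\]
\end{lemma}
\begin{proof}
We first show that $\gamma\hs\subsetneq\hs$ for some halfspace $\hs$ and some $\gamma\in\langle T\rangle$. Suppose not. By (M1) there is $w\in\langle T\rangle$ with $\rho(o,wo)>4\nu^2r$. By (M2) there is a halfspace $\hs$ such that the closed balls of radius $2\nu r$ about $o$ and $wo$ lie in $\hs^*$ and $\hs$ respectively.

We have $o\notin t\hs$ for $t\in T^{2\nu}$, whereas $o\in w^{-1}\hs$. By Lemma \ref{Elem}(2), $T^\nu\hs$ contains $\nu+1$ distinct halfspaces, and two of them are not transverse. These two are not nested, and both miss $o$, so they are disjoint. Hence $u\hs\subset\hs^*$ for some $u\in T^{2\nu}$. The inclusion is strict because $o\notin u\hs$. The same argument for $wTw^{-1}$, $wo$ and $\hs^*$ gives $v\in\langle T\rangle$ with $v\hs^*\subset\hs$. Then $vu\hs\subsetneq\hs$, a contradiction.

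Now let $\gamma\hs\subsetneq\hs$ and put $g=\gamma^{2\nu}$. By (M3), the closures of $\hs^*$ and $g\hs$ are disjoint. Let $a,b$ be a pair of gates for them, and let $\varphi$ be given by (M2). Let $\theta$ be $\varphi\circ\mu(a,b,\cdot)$, normalized affinely so that $\theta(a)=0$ and $\theta(b)=1$. Then $\theta=0$ on $\hs^*$ and $\theta=1$ on $g\hs$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RulerThm}]
Choose $o_n$ moved by at most $2\lambda_n$ by every element of $T_n$. Let $M$ be the ultralimit of $(X_n,d/\lambda_n,o_n)$. Sequences $t_n\in T_n$ define a symmetric set $T$ of isometries of $M$, with bounded displacement at the basepoint. This set has no common fixed point, because every $x_n\in X_n$ is moved at least $\lambda_n$ by some element of $T_n$. Let $g,a,b,\theta$ be given by Lemma \ref{Skewer}, with representatives $g_n\in T_n^m$ and $a_n,b_n\in X_n$. Let $L>0$ be a Lipschitz constant of $\theta$ for $d_\infty$.

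\textbf{Step 1: lifting $\theta$.} Choose a dense sequence $(p^j)$ in $I(a,b)$, with representatives $(p^j_n)$. Let $J(n)$ be the largest $J\le n$ such that
\[
|d(p_n^i,p_n^j)/\lambda_n-d_\infty(p^i,p^j)|\le1/J\quad\text{for all }i,j\le J.
\]
Then $\lim J(n)=\infty$. The function
\[
\tilde\theta_n(y)=\min_{j\le J(n)}\big(\theta(p^j)+L\,d(y,p_n^j)/\lambda_n\big)
\]
is $(L/\lambda_n)$-Lipschitz, and $\lim\tilde\theta_n(p_n^i)=\theta(p^i)$ for each $i$. By density, $\lim\tilde\theta_n(y_n)=\theta(y)$ whenever $(y_n)$ represents $y\in I(a,b)$. Define
\[
\theta_n(x)=\inf_{y\in X_n}\big(\tilde\theta_n(\mu(a_n,b_n,y))+L\kappa\,d(x,y)/\lambda_n\big).
\]
This function is $(L\kappa/\lambda_n)$-Lipschitz. By (C1), it differs from $\tilde\theta_n\circ\mu(a_n,b_n,\cdot)$ by at most $L\kappa/\lambda_n$. So (U) gives, for an arbitrary sequence $(x_n)$,
\begin{equation}\label{Lift}
\lim\theta_n(x_n)=\theta\big(\lim\mu(a_n,b_n,x_n)\big).
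\end{equation}
The map $\mu(a_n,b_n,\cdot)$ preserves medians up to a uniformly bounded error. Applying \eqref{Lift} to arbitrary sequences of triples and their medians, we get $\lim\dft\theta_n=0$.

\textbf{Step 2: nesting.} We claim that for almost every $n$,
\[
\theta_n(x)>1/3\ \Rightarrow\ \theta_n(g_nx)\ge2/3\qquad\text{for all }x\in X_n.
\]
Otherwise choose counterexamples $x_n$, and put
\[
y_n=\mu(a_n,b_n,x_n),\qquad y_n'=\mu(g_n^{-1}a_n,g_n^{-1}b_n,x_n),\qquad z_n=\mu(y_n,y_n',x_n).
\]
By (U), $(z_n)$ represents a point $z\in M$. In a median algebra, if $y=\mu(a,b,x)$, then
\[
\mu(a,b,\mu(y,y',x))=\mu(y,\mu(a,b,y'),y)=y .
\]
Hence $\mu(a_n,b_n,z_n)$ is uniformly close to $y_n$, and likewise $\mu(g_n^{-1}a_n,g_n^{-1}b_n,z_n)$ is uniformly close to $y'_n$. By (C3) and \eqref{Lift},
\[
\theta(z)=\lim\theta_n(x_n)\ge1/3,\qquad\theta(gz)=\lim\theta_n(g_nx_n)\le2/3 .
\]
This contradicts Lemma \ref{Skewer}.

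\textbf{Step 3: the function $f_n$.} Put $c=6L\kappa$ and $\tr(s)=\med(0,s,1)$. For $j\in\Z$, let
\[
\psi_j(x)=\tr(3\theta_n(g_n^{-j}x)-1).
\]
Each $\psi_j$ is $\frac12$-Lipschitz for $d_n$. By Step 2, $\psi_{j+1}(x)>0$ implies $\psi_j(x)=1$. So the sequence $(\psi_j(x))_j$ is identically $0$, identically $1$, or of the form $(\dots,1,1,s,0,0,\dots)$.

The last case occurs at a point where $\psi_0=1/2$. Such a point exists, since $\psi_0(a_n)=0$ and $\psi_0(b_n)=1$ for almost every $n$. If the last case occurs at $x$, then it occurs at every $y$ with $d_n(x,y)\le1$. Therefore it occurs everywhere, and there is a unique function $f_n$ with $\psi_j=\tr(f_n-j)$ for all $j$. Clearly $f_n\circ g_n=f_n+1$.

If $|\tr(s-j)-\tr(t-j)|\le\epsilon<1$ for all $j\in\Z$, then $|s-t|\le2\epsilon$. It follows that $f_n$ is locally $1$-Lipschitz, hence $1$-Lipschitz. It also follows that $\lim\dft f_n=0$, since $\sup_j\dft\psi_j$ tends to $0$ by Step 1 and (C3). Subtract a constant to get $f_n(o_n)=0$, and take $K=2mc$.

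\textbf{Step 4: property (R2).} Suppose that $F_i=f_n\circ\gamma_i+c_i$, for $0\le i\le\nu$, pairwise cross. Choose a set $E$ of at most $p=2\nu(\nu+1)$ points witnessing this, and let $\Pi,\pi,\iota$ be given by (C2). We may assume that $\pi(E)$ generates $\Pi$, so that $|\Pi|\le P:=2^{2^p}$.

There is a sequence $\eta_n$ with limit $0$, independent of these choices, such that $\dft(F_i\circ\iota)\le\eta_n$ and $|F_i\circ\iota\pi-F_i|\le\eta_n$ on $E$. Choose $s_i\in(-\frac12,\frac12)$ at distance at least $1/(2P+2)$ from all values of $F_i\circ\iota$. If $\eta_n<1/(2P+2)$, then the set $\{F_i\circ\iota>s_i\}$ and its complement are convex in $\Pi$. The points of $\pi(E)$ show that these $\nu+1$ halfspaces are pairwise transverse. This is impossible, so (R2) holds for almost every $n$.
\end{proof}

\begin{corollary}\label{ShortTrans}
For every type there are $R_1$ and $m_1$ such that, for every action of that type and every finite symmetric $T$ with $\lambda(T,X)\ge R_1$, some $g\in T^{m_1}$ has $\tau(g)\ge1$.
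\end{corollary}
\begin{proof}
Otherwise there are sets $T_n$ with $\lambda_n\ge n$ and no such element in $T_n^n$. But the elements $g_n\in T_n^m$ of Theorem \ref{RulerThm} satisfy $\tau(g_n)\ge\lambda_n/c$ in the original metric.
\end{proof}

\section{Rulers without short free pairs}\label{Rigid}

The main result of this section uses no median structure beyond (R2).

\begin{theorem}\label{RigidThm}
For all $\nu,K$ there are $N,C$ with the following property. Let $(f,g)$ be a $(\nu,K)$-ruler, and let $S$ be a finite symmetric set containing $g$. If $S^N$ contains no free pair, then $\langle S\rangle$ has a subgroup $\Lambda$ of index at most $2\nu$ such that
\[
\osc(f\circ\gamma-f)\le C\quad\text{for all }\gamma\in\Lambda .
\]
\end{theorem}

A \emph{copy} of $(f,g)$ is a pair $(\epsilon f\circ\gamma^{-1}+k,\ \gamma g^\epsilon\gamma^{-1})$ with $\epsilon=\pm1$, $\gamma\in G$ and $k\in\Z$. Copies are again $(\nu,K)$-rulers. Below, $(f,g)$ and $(f',g')$ denote arbitrary copies of one fixed ruler, and we often name a copy by its function. The pair $(g,g')$ is \emph{$N$-tame} if no two words of length at most $N$ in $g^{\pm1},g'^{\pm1}$ form a free pair. All constants depend only on $\nu$, $K$ and the constants named in the hypotheses.

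\subsection{Comparing two copies}

\begin{lemma}\label{Width}
\begin{enumerate}
\item If $b\in G$, $u<v$ and $b\{f>u\}\subset\{f\ge v\}$, then $\tau(b)\ge v-u$.
\item Let $t\ge0$, and suppose that for all $x,y\in X$,
\begin{equation}\label{Order}
f'(y)\ge f'(x)+4\ \Rightarrow\ f(y)\ge f(x)-t .
\end{equation}
Then $\osc(f-f')\le2t+24$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $A=\{f>u\}$. It suffices to show that $d(X\setminus A,b^kA)\ge k(v-u)$ for $k\ge1$. This is clear for $k=1$. For small $\eta>0$, a geodesic from $X\setminus A$ to $b^{k+1}A$ contains a point where $f=v-\eta$. That point is at distance at least $v-u-\eta$ from the start. It lies outside $bA$, so by induction it is at distance at least $k(v-u)$ from the end.

(2) For integers $u,v$, the distance $d(\{f\le u\},\{f\ge v\})$ depends only on $v-u$, and it is the same for all copies. Call it $W(v-u)$. Then $W(k)=0$ for $k\le0$, and $W(k+1)\ge W(k)+1$ for $k\ge0$ because $X$ is geodesic. Rounding to integers, we deduce the following for copies $f_1,f_2$ and real $u_i,v_i$: if $\{f_1\le u_1\}\subset\{f_2\le u_2\}$ and $\{f_1\ge v_1\}\subset\{f_2\ge v_2\}$, then
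\[
v_2-u_2\le\max(v_1-u_1,0)+4 .
\]
Fix $x,y$, and put $r=f'(y)-f'(x)$ and $q=f(y)-f(x)$. By \eqref{Order},
\begin{align*}
\{f'\le f'(x)-4\}&\subset\{f\le f(x)+t\},&\{f'\ge f'(y)+4\}&\subset\{f\ge f(y)-t\},\\
\{f\le f(x)-t-1\}&\subset\{f'\le f'(x)+4\},&\{f\ge f(y)+t+1\}&\subset\{f'\ge f'(y)-4\}.
\end{align*}
The two rows give, respectively,
\[
q-2t\le\max(r+8,0)+4,\qquad r-8\le\max(q+2t+2,0)+4 .
\]
Exchanging $x$ and $y$ if necessary, assume $r\ge0$. The first inequality gives $q-r\le2t+12$. If $r>12$, the second gives $r-q\le2t+14$. If $r\le12$, the first inequality for the pair $(y,x)$ gives $-q\le2t+12$, so $r-q\le2t+24$.
\end{proof}

Relative to $f$, we attach to $f'$ two intervals, possibly unbounded:
\[
\I(f')=\Big(\inf_{\{f'>1\}}f,\ \sup_{\{f'<-1\}}f\Big),\qquad
\J(f')=\Big[\inf_{\{f'\ge-1\}}f,\ \sup_{\{f'\le1\}}f\Big].
\]
Then $\I(f')\subset\J(f')$. We write $|\cdot|$ for length, with $|\emptyset|=0$. If $|\I(f'+k)|\le t$ for all $k\in\Z$, then \eqref{Order} holds. Hence
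\begin{equation}\label{IOsc}
\osc(f-f')\le2\sup_{k\in\Z}|\I(f'+k)|+24,\qquad |\J(f')|\le\osc(f-f')+2 .
\end{equation}

The next lemma says that these lengths cannot occur at many different scales.

\begin{lemma}\label{Gap}
There are no copies $f_0,\dots,f_\nu$ such that all $\J(f_i)$ are bounded and $|\I(f_{i+1})|>|\J(f_i)|+1$ for all $i<\nu$.
\end{lemma}
\begin{proof}
Precomposing $f_i$ with $g^k$ translates both of its intervals by $-k$. So we may assume that $\J(f_i)\subset\I(f_{i+1})$, and then $\J(f_i)\subset\I(f_j)$ for all $i<j$.

We have $f_i<-1$ wherever $f$ is below $\J(f_i)$, and $f_i>1$ wherever $f$ is above $\J(f_i)$. By the definition of $\I(f_j)$, there is therefore a point with $f_j>1$ and $f_i<-1$, and a point with $f_j<-1$ and $f_i>1$. Points where $f$ is very large or very negative give the other two sign patterns. So the $f_i$ pairwise cross, contradicting (R2).
\end{proof}

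For $\gamma\in G$, put
\[
\|\gamma\|=\min\{\osc(f\circ\gamma-f),\ \osc(f\circ\gamma+f)\}\in[0,\infty].
\]
At most one of the two oscillations is finite. We have $\|\gamma^{-1}\|=\|\gamma\|$ and $\|\gamma\gamma'\|\le\|\gamma\|+\|\gamma'\|$.

\begin{lemma}\label{Group}
For every $C$ there is $C'$ such that $\|\cdot\|\le C'$ on the subgroup generated by $\{\gamma:\|\gamma\|\le C\}$.
\end{lemma}
\begin{proof}
Put $t_0=0$ and $t_{i+1}=2t_i+C+27$. Suppose that some word in these generators has $\|\cdot\|>2t_\nu+24$. For each $i\le\nu$, it has a prefix $\gamma_i$ with
\[
2t_i+24<\|\gamma_i\|\le2t_i+24+C .
\]
By \eqref{IOsc}, some copy $f_i=\pm f\circ\gamma_i+k_i$ satisfies $|\I(f_i)|>t_i$ and $|\J(f_i)|\le t_{i+1}-1$. This contradicts Lemma \ref{Gap}.
\end{proof}

\subsection{From local to global}
The copies $f,f'$ are \emph{$C$-pinched} if
\[
\{f\ge C\}\subset\{f'>-C\}\quad\text{and}\quad\{f'\ge C\}\subset\{f>-C\}.
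\]
This condition compares the two functions only near level $0$. It is unchanged when both are negated.

\begin{lemma}\label{Local}
For every integer $C\ge2$ there are $C',N$ with the following property. If $f,f'$ are $C$-pinched and $(g,g')$ is $N$-tame, then
\[
\{f\ge C'\}\subset\{f'>2\}\quad\text{and}\quad\{f\le-C'\}\subset\{f'<-2\}.
\]
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the first inclusion. Put $b=g'^{\,2C}$ and $P=\{f>-C\}$. For $i\ge1$,
\begin{equation}\label{Push}
b^i\{f\ge C\}\subset b^i\{f'>-C\}\subset\{f'>C\}\subset P .
\end{equation}
Fix an integer $A>2\nu CK+2$, and put $u_i=C+1+(\nu-i)A$ for $0\le i\le\nu$. The sets
\[
U_i=b^i\{f>u_i+1\},\qquad V_i=b^i\{f\ge u_i-1\}
\]
all lie in $P$. By (R2), there are $i<j$ such that $f\circ b^{-i}-u_i$ and $f\circ b^{-j}-u_j$ do not cross. We go through the four cases of \eqref{NoCross}.

Since $U_i=b^ig^{u_i+1+C}P$, the case $U_i\cap U_j=\emptyset$ gives a free pair of bounded length by Lemma \ref{Elem}(1). It is excluded for $N$ large. The case $V_i\cup V_j=X$ is impossible because $P\ne X$. If $U_j\subset V_i$, then Lemma \ref{Width}(1) gives $\tau(b^{j-i})\ge A-2$, whereas $\tau(b^{j-i})\le2\nu CK$.

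Therefore $U_i\subset V_j$. By \eqref{Push},
\[
\{f>u_i+1\}\subset b^{j-i}\{f\ge C\}\subset\{f'>2\},
\]
so $C'=u_0+2$ works.
\end{proof}

Repeated use of Lemma \ref{Local} carries pinching from one level to the next, with growing constants. Lemma \ref{Gap} prevents this growth.

\begin{lemma}\label{Global}
For every integer $C\ge2$ there are $C',N$ with the following property. If $f,f'$ are $C$-pinched and $(g,g')$ is $N$-tame, then $\osc(f-f')\le C'$.
\end{lemma}
\begin{proof}
Suppose that $|\I(f'+k)|\le t$ for some integers $k$ and $t\ge0$. Then $\inf_{\{f'+k>1\}}f$ is finite. If $l$ is its integer part, then $f-l$ and $f'+k$ are $(t+2)$-pinched. The group elements of these copies are still $g$ and $g'$. By Lemma \ref{Local}, there is an integer $\Phi(t)>t$ such that
\begin{equation}\label{Step}
|\I(f'+k)|\le t\ \Rightarrow\ |\J(f'+k\pm1)|\le\Phi(t)-1,
\end{equation}
provided $N$ is large enough in terms of $t$.

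Lemma \ref{Local} also gives an integer $t_0$, depending on $C$, with $|\I(f')|\le t_0$. Put $t_{i+1}=\Phi(t_i)$, and choose $N$ so that \eqref{Step} holds for $t=t_0,\dots,t_\nu$.

Suppose that $|\I(f'+k)|>t_\nu$ for some $k$. Move through the integers from $0$ to $k$. For $0\le i\le\nu$, let $k_i$ be the first one with $|\I(f'+k_i)|>t_i$. Applying \eqref{Step} at the preceding integer gives $|\J(f'+k_i)|\le t_{i+1}-1$. The copies $f'+k_i$ then contradict Lemma \ref{Gap}. Hence $|\I(f'+k)|\le t_\nu$ for all $k$, and \eqref{IOsc} finishes the proof.
\end{proof}

\begin{lemma}\label{Power}
There are $r_0,C_0,N$ with the following property. If $(g,g')$ is $N$-tame, then for some $1\le r\le r_0$,
\[
\osc(f\circ g'^{\,rk}-f)\le C_0\quad\text{for all }k\in\Z .
\]
\end{lemma}
\begin{proof}
By Ramsey's theorem, choose $r_0$ so that every $16$-coloring of the pairs in $\{0,\dots,r_0\}$ has a monochromatic set of size $\nu+2$. Fix an integer $A\ge K+3$, and put $D=r_0A+2$ and $b=g'$.

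Call an integer $u$ \emph{high} if three of the sets $b^i\{f\ge u\}$, $0\le i\le r_0$, are pairwise disjoint. Call it \emph{low} if the same holds for the sets $b^i\{f\le u\}$. High integers are bounded below, and low integers are bounded above.

\begin{claim}
For some $u\in\Z$, the integer $u+D$ is not high and $u-D$ is not low.
\end{claim}
\begin{proof}[Proof of Claim]
Otherwise there is a largest $u$ such that $u-D$ is low, and then $u+1+D$ is high. Put
\[
P=\{f\ge u+1+D\},\qquad Q=\{f\le u-D\},\qquad e=2D+1 .
\]
There are $i,j,l\in[-r_0,r_0]$ such that $b^iP$ and $b^jP$ are disjoint subsets of $X\setminus P$, and $b^lQ\subset X\setminus Q$. Since $g^{-e}(X\setminus P)\subset Q$ and $g^e(X\setminus Q)\subset P$, the element $w=g^eb^lg^{-e}$ maps $X\setminus P$ into $P$. So $wb^i,wb^j$ form a free pair, which is excluded for $N$ large.
\end{proof}

Replace $f$ by $f-u$. For each sign $\epsilon$, consider the functions $f\circ b^{-i}-\epsilon iA$, for $0\le i\le r_0$. Let $i<j$ and $r=j-i$, and suppose that the $i$-th and $j$-th functions do not cross. One of the two inclusions in \eqref{NoCross} would give $\tau(b^r)\ge rA-2>rK$, by Lemma \ref{Width}(1). The other three cases imply, respectively:
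\begin{enumerate}
\item[(a)] $b^i\{f\ge D\}\cap b^j\{f\ge D\}=\emptyset$;
\item[(b)] $b^i\{f\le-D\}\cap b^j\{f\le-D\}=\emptyset$;
\item[(c)] $b^{\epsilon r}\{f\ge D\}\subset\{f>-D\}$.
\end{enumerate}
Color each pair $\{i,j\}$ by recording, for each of the two signs, one valid alternative among crossing, (a), (b) and (c). On a monochromatic set of size $\nu+2$, crossing is excluded by (R2), and (a) and (b) are excluded by the Claim. So (c) holds for both signs and the same $r$.

This says that $f$ and $f\circ b^{-r}$ are $D$-pinched. The group element of the second copy is $b^rgb^{-r}$. For $N$ large, Lemma \ref{Global} therefore bounds $\osc(f\circ b^{-r}-f)$. Lemma \ref{Group} then gives a common bound for all powers of $b^r$.
\end{proof}

\subsection{Proof of Theorem \ref{RigidThm}}
Let $r_0,C_0,N$ be given by Lemma \ref{Power}. Put
\[
p=\nu(\nu+1),\qquad E=2C_0+K(r_0+1)+2,\qquad C_1=2pE+24 .
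\]

\begin{claim}
Let $(f_0,g_0),\dots,(f_\nu,g_\nu)$ be copies such that all pairs $(g_i,g_j)$ are $N$-tame. Then $\osc(f_j-\epsilon f_i)\le C_1$ for some $i<j$ and some sign $\epsilon$.
\end{claim}
\begin{proof}[Proof of Claim]
Fix $i<j$. By Lemma \ref{Power}, there is $b=g_i^r$, with $1\le r\le r_0$, such that $\osc(f_j\circ b^k-f_j)\le C_0$ for all $k$. For a fixed point $x_0\in X$, the map $k\mapsto f_j(b^kx_0)-f_j(x_0)$ is additive up to $C_0$. So it is within $C_0$ of a linear map $k\mapsto krs_{ij}$, and $|s_{ij}|\le\tau(g_i)\le K$. Consequently the function
\[
\delta_{ij}=f_j-s_{ij}f_i\qquad\text{satisfies}\qquad|\delta_{ij}\circ b^k-\delta_{ij}|\le2C_0\quad\text{for all }k .
\]

Suppose that $\osc\delta_{ij}\le pE$ for some $i<j$. Then $s_{ij}\ne0$, since $f_j$ is unbounded; let $\epsilon$ be its sign. Now $\epsilon f_i(y)\ge\epsilon f_i(x)$ implies $f_j(y)\ge f_j(x)-pE$, and Lemma \ref{Width}(2) gives the Claim.

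Otherwise choose, for each $i<j$, two points at which the values of $\delta_{ij}$ differ by more than $pE$. This gives a list of $p$ points. Let $u_i$ be the mean of $f_i$ over the list. The mean of $\delta_{ij}$ is $\bar\delta=u_j-s_{ij}u_i$, so the list contains points $x^+,x^-$ with $\pm(\delta_{ij}(x^\pm)-\bar\delta)>E$.

Applying powers of $b$ to $x^\pm$, we can put the value of $f_i-u_i$ in $(1,1+r]$ or in $[-1-r,-1)$, as we wish. At the resulting point $x$,
\begin{align*}
\pm(f_j(x)-u_j)&=\pm(\delta_{ij}(x)-\bar\delta)\pm s_{ij}(f_i(x)-u_i)\\
&>E-2C_0-K(r_0+1)>1 .
\end{align*}
So the functions $f_i-u_i$ pairwise cross, contradicting (R2).
\end{proof}

Assume that $S^{(2\nu+1)N}$ contains no free pair. Let $H$ be generated by the elements $\gamma\in\langle S\rangle$ with $\|\gamma\|\le C_1$. If $H$ had index greater than $\nu$, then by Lemma \ref{Elem}(2) there would be $a_0,\dots,a_\nu\in S^\nu$ in distinct cosets $Ha_i$. The Claim, applied to the copies $(f\circ a_i,a_i^{-1}ga_i)$, gives $\|a_ja_i^{-1}\|\le C_1$ for some $i<j$. This is a contradiction.

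So $H$ has index at most $\nu$. By Lemma \ref{Group}, $\|\cdot\|$ is bounded on $H$ by a constant $C$. The elements of $H$ with $\osc(f\circ\gamma-f)<\infty$ form a subgroup $\Lambda$ of index at most $2$ in $H$, and this subgroup has the required property. \qed

\section{Commutators do not translate}\label{Comm}

The error $C$ in Theorem \ref{RigidThm} may be much larger than the amount by which $g$ translates $f$. So a naive estimate does not prevent $g$ from being a commutator. We now use the median structure to rule this out.

\begin{proposition}\label{CommProp}
In the setting of Theorem \ref{RulerThm}, let $C\ge1$, and let $\Lambda_n\le G_n$ be subgroups such that $\osc(f_n\circ\gamma-f_n)\le C$ for all $\gamma\in\Lambda_n$. Then there is no $l$ such that, for almost every $n$, the element $g_n$ is a product of $l$ commutators of elements of $\Lambda_n$.
\end{proposition}
\begin{proof}
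Suppose there is such an $l$. Discarding a negligible set of indices, we may assume that everything holds for all $n$. Put $\Lambda=\prod_n\Lambda_n$, $g=(g_n)$ and $o=(o_n)$. Let $M$ be the ultralimit of $(X_n,d_n,o_n)$, with its median metric $\rho$.

Let $Y$ be the set of sequences $x=(x_n)$ for which $f(x):=\lim f_n(x_n)$ is finite. These sequences need not represent points of $M$. Put
\[
\Lambda_0=\{\gamma\in\Lambda:\gamma o\in Y\},\qquad t(\gamma)=f(\gamma o).
\]
On $\Lambda_n$, the map $\gamma\mapsto f_n(\gamma o_n)$ is a quasimorphism of defect at most $C$. Hence $\Lambda_0$ is a normal subgroup of $\Lambda$ that contains all commutators. Moreover, for $a,b\in\Lambda$ and $\gamma\in\Lambda_0$,
\begin{equation}\label{QM}
|t(a\gamma a^{-1})-t(\gamma)|\le3C,\qquad|t([a,b])|\le5C .
\end{equation}
The group $\Lambda_0$ contains $g$ and acts on $Y$.

\textbf{Step 1: a lattice.} For $x\in Y$, let $v(x)\in\R^{\Lambda_0}$ be the vector with coordinates $f(\gamma x)$, and put $V=v(Y)$. The group $\Lambda_0$ acts on $V$ by permuting coordinates, and $v$ is equivariant. Each coordinate of $v(y)-v(x)$ is within $C$ of $f(y)-f(x)$. In particular, for the coordinatewise order,
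\begin{equation}\label{Mono}
f(y)\ge f(x)+C\ \Rightarrow\ v(x)\le v(y).
\end{equation}
Apply $\mu$ to sequences termwise. By Theorem \ref{RulerThm}(2) and (C3), $Y$ is closed under $\mu$, and $v(\mu(x,y,z))$ is the coordinatewise median of $v(x),v(y),v(z)$. Taking $z=g^{\mp k}o$ with $k$ large, we see that $V$ is closed under coordinatewise minimum $\wedge$ and maximum $\vee$.

\textbf{Step 2: an additive length.} For $u\le w$ in $V$, define
\[
\ell(u,w)=\sup\Big\{\sum_{i=1}^r\|v_i-v_{i-1}\|_\infty:\ u=v_0\le v_1\le\dots\le v_r=w\text{ in }V\Big\}.
\]
To see that this is finite, choose $k$ so that $p=g^{-k}o$ and $q=g^ko$ satisfy $v(p)\le u$ and $w\le v(q)$. Given a chain $v_i=v(x^i)$, put $y^{-1}=p$ and $y^i=\mu(y^{i-1},x^i,q)$. By induction $v(y^i)=v_i$. By (U), each $y^i$ represents a point of $M$ lying in $I(y^{i-1},q)$. Hence
\[
\sum_i\rho(y^{i-1},y^i)\le\rho(p,q).
\]
Also $\|v_i-v_{i-1}\|_\infty\le d_\infty(y^{i-1},y^i)$, since the $f_n$ are $1$-Lipschitz. As $d_\infty$ and $\rho$ are bi-Lipschitz equivalent, $\ell(u,w)<\infty$.

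Next we show that $\ell(u,w)=\ell(u,z)+\ell(z,w)$ whenever $u\le z\le w$. Concatenating chains gives one inequality. For the other, a chain $(v_i)$ from $u$ to $w$ yields a chain $(v_i\wedge z)$ from $u$ to $z$ and a chain $(v_i\vee z)$ from $z$ to $w$. The triangle inequality applies because
\[
v_i-v_{i-1}=(v_i\wedge z-v_{i-1}\wedge z)+(v_i\vee z-v_{i-1}\vee z).
\]

\textbf{Step 3: a homomorphism.} For arbitrary $u,w\in V$, put $\Psi(u,w)=\ell(z,w)-\ell(z,u)$, where $z\in V$ is a common lower bound. By Step 2 this does not depend on $z$. The function $\Psi$ is $\Lambda_0$-invariant, satisfies $\Psi(u,w)+\Psi(w,w')=\Psi(u,w')$, and is nonnegative when $u\le w$. Therefore
\[
\chi(\gamma)=\Psi(v(o),v(\gamma o))
\]
is a homomorphism $\Lambda_0\to\R$, and $v(\gamma o)\le v(\gamma'o)$ implies $\chi(\gamma)\le\chi(\gamma')$.

For an integer $k\ge C$ we have $\chi(g^k)=\ell(v(o),v(g^ko))\ge k$. So we may rescale $\chi$ to get $\chi(g)=1$. Comparing $\gamma$ with powers of $g$ by means of \eqref{Mono}, we obtain
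\[
|\chi(\gamma)-t(\gamma)|\le C+1\quad\text{for all }\gamma\in\Lambda_0 .
\]

Let $a,b\in\Lambda$. By \eqref{QM}, the homomorphism $\gamma\mapsto\chi(a\gamma a^{-1})-\chi(\gamma)$ is bounded on $\Lambda_0$, so it vanishes. Since $[a^{k+1},b]=a[a^k,b]a^{-1}\cdot[a,b]$, it follows that $\chi([a^k,b])=k\chi([a,b])$ for all $k\ge1$. The left side is bounded, again by \eqref{QM}, so $\chi([a,b])=0$. But $g$ is a product of $l$ such commutators and $\chi(g)=1$. This is a contradiction.
\end{proof}

\section{Uniform exponential growth}\label{UEG}

The last three sections combine into the following statement, which needs no properness assumption. For a group $\Gamma$, let $\Gamma_*$ be the intersection of all its subgroups of index at most $2\nu$.

\begin{proposition}\label{Key}
For every type $(\nu,\kappa,h)$ there are $R_2,N_2$ such that the following holds for every action of that type. Let $S$ be finite and symmetric, and put
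\[
T=\{[a,b]:a,b\in S\cap\langle S\rangle_*\}.
\]
If $\lambda(T,X)\ge R_2$, then $S^{N_2}$ contains a free pair.
\end{proposition}
\begin{proof}
Otherwise there are actions and sets $S_n,T_n$ such that $\lambda(T_n,X_n)\ge n$ and $S_n^n$ contains no free pair. Theorem \ref{RulerThm} gives $(\nu,K)$-rulers $(f_n,g_n)$ with $g_n\in T_n^m\subset S_n^{4m}$. For almost every $n$, Theorem \ref{RigidThm} applies to $S_n^{4m}$. It gives a subgroup $\Lambda_n\le\langle S_n\rangle$ of index at most $2\nu$, with a constant $C$ independent of $n$. Since $\langle S_n\rangle_*\le\Lambda_n$, the element $g_n$ is a product of $m$ commutators of elements of $\Lambda_n$. This contradicts Proposition \ref{CommProp}.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Put $R=\max(R_1,R_2)$, with $R_1$ from Corollary \ref{ShortTrans}, and assume \eqref{UP}. Then
\begin{equation}\label{Big}
|T|>B\ \Rightarrow\ \lambda(T,X)\ge R\qquad\text{for every finite }T\subset G .
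\end{equation}
We first treat sets of bounded size.

\begin{lemma}\label{Bounded}
For every $k$ there is $N(k)$, depending only on $k$, $B$ and the type, with the following property. If $S$ is symmetric, $|S|\le k$, and $\Gamma=\langle S\rangle$ is not virtually abelian, then $S^{N(k)}$ contains a free pair.
\end{lemma}
\begin{proof}
There are at most $((2\nu)!)^k$ homomorphisms from $\Gamma$ to the symmetric group on $2\nu$ letters. So $\Gamma_*$ has index at most some $J=J(k,\nu)$. It is generated by $U=\Gamma_*\cap S^{2J-1}$ \cite{ShW}.

The center of $\Gamma_*$ has infinite index, so some $u\in U$ has an infinite conjugacy class in $\Gamma_*$. By Lemma \ref{Elem}(2), the elements of $U^B$ give at least $B+1$ distinct conjugates of $u$. Hence there are at least $B+1$ distinct commutators $[a,u]$ with $a\in U^B$. By \eqref{Big}, Proposition \ref{Key} applies to $S^{(2J-1)B}$.
\end{proof}

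To remove the dependence on $k$, we need uniform control of virtually abelian subgroups. Put $Q=3^{\nu^2}$.

\begin{lemma}\label{Jordan}
Every finitely generated virtually abelian $H\le G$ has a subgroup $H_0$ of index at most $Q$ whose elements each have at most $QB$ conjugates in $H$.
\end{lemma}
\begin{proof}
By \eqref{Big} and Corollary \ref{ShortTrans}, finite subgroups of $G$ have order at most $B$. The same two facts, applied to $\{a^j:|j|\le B\}$, give $\tau(a)\ge1/(m_1B)$ for every $a$ of infinite order.

Let $A\cong\Z^r$ be a normal subgroup of finite index in $H$. On $A$ the function $\tau$ is homogeneous and subadditive, so it extends to a seminorm on $\R^r$. If the seminorm vanished on a line, then Dirichlet approximation would give nonzero elements of $A$ with arbitrarily small $\tau$. So it is a norm. Since $d(x,ax)\ge\tau(a)$, the orbit map $A\to X$ is a quasi-isometric embedding. Bowditch's rank theorem gives $r\le\nu$.

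Let $H_0$ be the centralizer of $A$ in $H$. Then $H/H_0$ is a finite subgroup of $\mathrm{GL}_r(\Z)$. It embeds in $\mathrm{GL}_r(\Z/3)$ by Minkowski's lemma, so it has order at most $Q$. The center of $H_0$ has finite index, so $[H_0,H_0]$ is finite by Schur's theorem, and hence has order at most $B$. Thus the centralizer of any element of $H_0$ has index at most $B$ in $H_0$, and at most $QB$ in $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that $\Gamma=\langle S\rangle$ is not virtually abelian. Let $\Delta$ be the subgroup of elements with finite conjugacy class. It has infinite index: otherwise it would be finitely generated, and its center would have finite index in $\Gamma$.

By Lemma \ref{Elem}(2), there are $x_0,\dots,x_Q\in S^Q$ in distinct cosets of $\Delta$. By the same lemma, for each $i<j$ we can choose $QB+1$ elements of $S^{QB}$ that conjugate $x_i^{-1}x_j$ to distinct elements. Let $S'\subset S^{QB}$ consist of the $x_i$, all these conjugators, their inverses and $1$. Then $|S'|\le k$ for some $k$ depending only on $Q$ and $B$.

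If $\langle S'\rangle$ were virtually abelian, then some $x_i^{-1}x_j$ with $i<j$ would lie in the subgroup $H_0$ of Lemma \ref{Jordan}. It would then have at most $QB$ conjugates in $\langle S'\rangle$, contrary to the construction. So Lemma \ref{Bounded} applies to $S'$, and we may take $N=QB\cdot N(k)$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{ProdCor}]
On a geodesic hyperbolic space, centers of triangles define a coarse median of rank at most $1$ \cite{Bow13}, which all isometries preserve up to a uniform error. On a product of $l$ such spaces with the $\ell_1$-metric, the coordinatewise median has rank at most $l$. So a factor-preserving action is a coarse median action, and Theorem \ref{Main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{HHGCor}]
A Cayley graph of a hierarchically hyperbolic group carries a coarse median of finite rank \cite[Theorem 7.3]{BHS}. This median is determined up to bounded error by its projections to the associated hyperbolic spaces, so the group coarsely preserves it; see also \cite[Section 2]{Fio24}. The action on the Cayley graph is uniformly proper, so Theorem \ref{Main} applies.
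\end{proof}

\begin{proof}[Proof of Corollary \ref{CubeCor}]
With the piecewise $\ell_1$-metric, the complex $X$ is a geodesic median space of rank at most $D$. Finitely generated median algebras are finite, so the action has type $(D,1,0)$. This remains true after any rescaling of the metric. Let $R$ be the constant of Theorem \ref{Main} for this type.

Each hyperplane defines a $1$-Lipschitz coordinate $X\to[0,1]$, up to the flip $s\mapsto1-s$, which equals $0$ or $1$ outside its carrier. At a given point $x$, at most $D$ coordinates are not integers. So there is $s\in(0,\frac12)$ such that all coordinates of $x$ are at distance at least $\eta=1/(4D+4)$ from $s$ and from $1-s$.

For $y\in X$, round to $0$ or $1$ those coordinates that lie outside $(s,1-s)$, and let the others vary. This determines a face $F(y)$ of the smallest cube containing $y$. The map $F$ is equivariant, and $F(y)=F(x)$ whenever $d(x,y)<\eta$. So the elements moving $x$ by less than $\eta$ stabilize the cube $F(x)$, and there are at most $2^DB$ of them. After multiplying the metric by $2R/\eta$, condition \eqref{UP} holds with $2^DB$ in place of $B$. Theorem \ref{Main} completes the proof.
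\end{proof}

\end{document}
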